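\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Almost every cut-and-project set is uniformly spread]{Almost every cut-and-project set of dimension at least two is uniformly spread}
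\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded displacement (BD) equivalence of cut-and-project sets in $\R^d$. Let $d\ge2$, and let the window be a convex body, a Lipschitz domain, or any set with a sufficiently small boundary. We prove that for almost every lattice the resulting point sets are BD-equivalent to a lattice. The dimension $m$ of the internal space is arbitrary, whereas earlier results for general windows required $d$ to grow with $m$. As an application, a ball and a cube of equal volume in $\R^m$, $m\ge2$, are equidecomposable by a group of translations with $m+2$ generators, and by no such group with fewer generators.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A bijection between two discrete subsets of $\R^d$ is a \emph{BD-map} if the distances between points and their images are bounded. Two sets joined by such a map are \emph{bounded displacement (BD) equivalent}, and a set that is BD-equivalent to a lattice is \emph{uniformly spread}. For a space $\X$ of Delone sets we write $\BD(\X)$ for the set of BD classes that meet $\X$.

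Solomon \cite{So20} discovered substitution tiling spaces with $\abs{\BD(\X)}=2^{\aleph_0}$. This turned out to be an instance of a dichotomy. In a compact space of Delone sets that is minimal under translations, either all elements are uniformly spread and $\abs{\BD(\X)}=1$, or none is and $\abs{\BD(\X)}=2^{\aleph_0}$. This was proved by Smilansky and Solomon \cite{SS}, see also \cite{FGS} and the survey \cite{SSsurvey}. It leaves the problem of deciding which alternative holds. For substitution tilings there is an eigenvalue criterion \cite{So14}. Here we treat typical members of the other main family of mathematical quasicrystals, the cut-and-project sets.

Let $d,m\ge1$ and $n=d+m$. A \emph{window} is a bounded set $W\subset\R^m$ with non-empty interior and with $\vol(\partial W)=0$. For a lattice $L\subset\R^n=\R^d\times\R^m$ and $x\in\R^n$ put
\[
\Lambda(L,W,x):=\{z\in\R^d \mid (z,y)\in L+x \text{ for some } y\in W\}.
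\]
For $d=1$, uniform spread of these sets is the classical subject of bounded remainder sets \cite{Kesten,GL}. Uniformly spread examples with windows adapted to the lattice appear in \cite{DO,HK}, and the case $m=1$ is studied in \cite{Ha1}. The main general result is due to Haynes, Kelly and Weiss \cite[Theorem 1.2]{HKW}. They obtain uniform spread for almost every choice of the physical space in two situations:
\begin{itemize}
\item $d\ge2$ and the window is a box aligned with the coordinate axes of the lattice;
\item $d>m+1$ and $\dim_M\partial W=m-1$, where $\dim_M$ is upper Minkowski dimension.
\end{itemize}
Further discrepancy estimates are given in \cite{RSW,KL}. The second situation excludes all planar sets, and in $\R^3$ it allows only $m=1$.

We remove the restriction on $m$. Below, \emph{almost every lattice} refers to the $\mathrm{SL}_n(\R)$-invariant probability measure $\mu$ on the space of lattices of covolume one.

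\begin{thm}\label{thm:main}
Let $d\ge2$ and $m\ge1$, and let $W\subset\R^m$ be a window with
\begin{equation}\label{eq:hyp}
\dim_M\partial W<m-\frac{m}{(d-1)(d+m)} .
\end{equation}
Then for almost every lattice $L\subset\R^{d+m}$ and every $x\in\R^{d+m}$ there is a BD-map from $\Lambda(L,W,x)$ onto $\vol(W)^{-1/d}\Z^d$. Its displacement is bounded independently of $x$.
\end{thm}

The right hand side of \eqref{eq:hyp} exceeds $m-1$. So for all $d\ge2$ and all $m$, the theorem covers every convex body, every polytope and every bounded Lipschitz domain, and also a range of fractal windows.

Laczkovich introduced uniform spread in his solution of Tarski's circle squaring problem, and Theorem \ref{thm:main} gives a sharp form of that result. For a subgroup $\Gamma\subset\R^m$, two sets are \emph{$\Gamma$-equidecomposable} if one can be partitioned into finitely many pieces whose translates, by suitable elements of $\Gamma$, partition the other.

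\begin{cor}\label{cor:squaring}
\begin{enumerate}
\item Let $A,B\subset\R^m$ be windows of equal volume whose boundaries have upper Minkowski dimension less than $m-\frac{m}{m+2}$, for instance two convex bodies of equal volume. Then for Lebesgue almost every $(u_1,\dots,u_{m+2})\in(\R^m)^{m+2}$ they are $(\Z u_1+\dots+\Z u_{m+2})$-equidecomposable, with Lebesgue measurable pieces.
\item If $m\ge2$ and $\Gamma\subset\R^m$ is generated by $m+1$ vectors, then a ball and a cube are not $\Gamma$-equidecomposable.
\end{enumerate}
\end{cor}

Laczkovich's planar argument \cite{La90} already uses only two translations of a torus, for regions bounded by suitable curves. In general dimension, the proofs known to us \cite{La92b,MU} use the $m$ periods of a torus together with a number of further translations that grows with $m$. They do allow rougher boundaries than we do. For the connection between equidecomposability and cut-and-project sets see also \cite{EGKL}.

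The next statement shows that Theorem \ref{thm:main} needs $d\ge2$, and that its exceptional set must depend on the window. Part (1) is in the spirit of Kesten's theorem \cite{Kesten}.

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item If $d=1$ and $W$ is any window, then for almost every $L$ none of the sets $\Lambda(L,W,x)$ is uniformly spread.
\item If $d\le m$, then for almost every $L$ there is a convex body $W$ for which none of the sets $\Lambda(L,W,x)$ is uniformly spread.
\end{enumerate}
\end{prop}

Let $\X_{L,W}$ be the orbit closure of $\Lambda(L,W,x)$, where $x$ is chosen so that $L+x$ misses $\R^d\times\partial W$. For almost every $L$ this space is minimal, see \S\ref{subsec:cp}. Theorem \ref{thm:main}, Proposition \ref{prop:sharp} and the dichotomy of \cite{SS} therefore give the following.

\begin{cor}
Let $W\subset\R^m$ be a window with $\dim_M\partial W=m-1$. For almost every $L$ we have $\abs{\BD(\X_{L,W})}=2^{\aleph_0}$ if $d=1$, and $\abs{\BD(\X_{L,W})}=1$ if $d\ge2$.
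\end{cor}

Theorem \ref{thm:main} is deduced from a counting estimate. Write $A^{(+\eps)}$ for the closed $\eps$-neighborhood of $A$, and call $W$ \emph{$\gamma$-regular} if $\vol((\partial W)^{(+\eps)})=O(\eps^\gamma)$ as $\eps\to0$. Throughout the paper, $\varphi:\R^d\to[0,1]$ is a fixed smooth, even, compactly supported function that is positive on $[-1,1]^d$ and has integral $1$.

\begin{thm}\label{thm:count}
Let $W\subset\R^m$ be a $\gamma$-regular window, $0<\gamma\le1$, and let
\begin{equation}\label{eq:kappa}
\kappa>\kappa_0:=\max\left\{\frac d2\Big(1+\frac1n-\frac\gamma m\Big),\ \frac{d(m-\gamma)}{m+\gamma(n-1)}\right\}.
\end{equation}
Then for almost every $L$ there is $C>0$ such that
\[
\sup_{x\in\R^n}\Big|\sum_{z\in\Lambda(L,W,x)}\varphi(z/R)-\vol(W)R^d\Big|\le CR^\kappa\qquad\text{for } R=1,2,4,8,\dots
\]
\end{thm}

For $\gamma=1$ we have $\kappa_0<d/2$. The error is then smaller than the square root of the main term, simultaneously for all translates. This is the strength that the planar case calls for, since the error has to be smaller than $R^{d-1}$.

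The supremum over $x$ is controlled by Dvir's theorem \cite{Dvir} on Kakeya sets over finite fields, and two of the ideas involved come from earlier work. Dhar and Dvir \cite{DD} showed that an unbalanced coset of a subspace contains many unbalanced cosets of smaller subspaces, to which a Kakeya-type bound applies. Ordentlich, Regev and Weiss \cite{ORW1,ORW2} transferred Kakeya bounds to random lattices through the Hecke correspondence, in order to study coverings by convex bodies in high dimension. These results were recently sharpened by Lund \cite{Lund}. Working modulo a prime $p$ costs a power of $p$, and in fixed dimension \cite[Theorem 1.1]{ORW2} gives a relative error of order $V^{-2/13}$ for a body of volume $V$. To get below $V^{-1/2}$ we prove an estimate for smooth functions that loses one factor of $p$ in the variance. We apply it separately to each dyadic layer around $\partial W$, with a prime adapted to that layer, and the thinness of the layer compensates for the loss.

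\begin{remark}
In \cite{HKW} the physical space varies, while the lattice and the window are fixed. The measure $\mu$ also randomizes the position of the lattice relative to the window. We make no claim about the smaller parameter space of \cite{HKW}.
\end{remark}

Uniformly spread Delone sets are bi-Lipschitz equivalent to lattices. For this weaker property, the hypothesis $\dim_M\partial W<m$ suffices for typical parameters \cite[Theorem 1.1]{HKW}, although not every cut-and-project set has it \cite{Ha2}. We do not know the answer to the following.

\begin{question}
Can \eqref{eq:hyp} be replaced by $\dim_M\partial W<m$ in Theorem \ref{thm:main}?
\end{question}

\section{Background and definitions}\label{sec:background}

We write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$. Points of $\R^d\times\R^m$ are denoted by $(z,y)$ and frequencies by $(\zeta,\xi)$. The dual of a lattice $L$ is $L^*$. The notation $X\ll Y$ means $\abs X\le CY$ for a constant $C$. The lemmas of this section are versions of known facts, and we prove them in the form that is needed.

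\subsection{Cut-and-project sets}\label{subsec:cp}
Call a lattice $L$ of covolume one \emph{irrational} if neither $L$ nor $L^*$ has a non-zero point in $\R^d\times\{0\}$ or in $\{0\}\times\R^m$. The two coordinate projections are then injective on $L$ and have dense images. For such $L$ the following facts are standard, see \cite[Chapter 7]{BG}. The sets $\Lambda(L,W,x)$ are Delone sets, the space $\X_{L,W}$ is minimal, and for every $x$ and every compactly supported Riemann integrable function $g$ on $\R^m$,
\begin{equation}\label{eq:weyl}
\lim_{R\to\infty}\frac1{\vol(B_R)}\sum_{(z,y)\in L+x,\ z\in B_R}g(y)=\int g ,
\end{equation}
where $B_R\subset\R^d$ is the ball of radius $R$ about the origin.

\subsection{Random lattices}\label{subsec:random}
A \emph{random lattice of covolume $c$} is $c^{1/n}L$, where $L$ has law $\mu$. Its dual is a random lattice of covolume $1/c$. Siegel's formula \cite{Siegel} states that for a random lattice $M$ of covolume $c$ and a Borel function $F\ge0$,
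\begin{equation}\label{eq:siegel}
\E\sum_{v\in M\smallsetminus\{0\}}F(v)=\frac1c\int F .
\end{equation}
Thus a Borel set $E$ contains a non-zero point of $M$ with probability at most $\vol(E)/c$. In particular, almost every lattice is irrational. In the other direction, a Borel set of infinite volume almost surely contains a non-zero point of $M$ \cite[Theorem 2.2]{AM}.

For a lattice $M$ of covolume $c$ and a bounded, compactly supported Borel function $f$ on $\R^n$, set
\[
D_f(M,x):=c\sum_{v\in M}f(x+v)-\int f .
\]
This is a function on the torus $\R^n/M$, which we equip with its Haar probability measure $\nu_M$. It has mean zero, and its Fourier coefficient at $\omega\in M^*\smallsetminus\{0\}$ is $\widehat f(\omega)$.

\begin{lem}\label{lem:random}
Let $M$ be a random lattice of covolume $c$.
\begin{enumerate}
\item $\E\norm{D_f(M,\cdot)}_{L^2(\nu_M)}^2=c\norm f_2^2$.
\item For a box $Q=\prod_{i=1}^n[0,r_i]$ we have $\PP(Q+M\ne\R^n)\le2^{n+1}c/\vol(Q)$.
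\end{enumerate}
\end{lem}

\begin{proof}
For (1), use Parseval's identity and apply \eqref{eq:siegel} to $M^*$ and $|\widehat f|^2$.

For (2), let $f$ be the indicator function of $\frac12Q$. Outside $\frac12Q+M$ we have $D_f=-\vol(\frac12Q)$. By (1), the expected measure of the complement of $\frac12Q+M$ in the torus is at most $2^nc/\vol(Q)$. If this measure is less than $\frac12$, then for every $x$ the sets $\frac12Q+M$ and $x-\frac12Q+M$ intersect, so that $x\in Q+M$. Now apply Markov's inequality.
\end{proof}

The next lemma expresses the symmetry of the Hecke correspondence, compare \cite[Proposition 2.1]{ORW1}.

\begin{lem}\label{lem:hecke}
Let $p$ be a prime, let $L$ have law $\mu$, and let $M$ be chosen uniformly among the sublattices of $L$ of index $p$. Then $M$ is a random lattice of covolume $p$. Conditionally on $M$, the group $L/M$ is uniformly distributed among the one-dimensional subspaces of $p^{-1}M/M\cong\F_p^n$.
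\end{lem}

\begin{proof}
The group $\mathrm{SL}_n(\Z)$ is transitive on the hyperplanes of $\F_p^n$. Hence $\mathrm{SL}_n(\R)$ is transitive on the space of pairs $(L,M)$, and this space has at most one invariant probability measure. The law in the statement is invariant. So is the law obtained by first choosing a random lattice $M$ of covolume $p$, and then a uniformly distributed lattice $L$ that contains $M$ with index $p$. The two laws therefore agree.
\end{proof}

\subsection{Kakeya sets over finite fields}
Call a one-dimensional subspace $\ell\subset\F_p^n$ \emph{rich} for $K\subset\F_p^n$ if some translate of $\ell$ contains at least $p/2$ points of $K$. The following is proved by Dvir's method \cite{Dvir} and a random rotation argument, as in \cite{EOT,ORW1}.

\begin{lem}\label{lem:kakeya}
If a proportion at least $\beta$ of the one-dimensional subspaces are rich for $K$, then $\#K\ge c_n\beta p^n$, where $c_n=1/(2^{n+1}n!)$.
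\end{lem}

\begin{proof}
Suppose first that $\beta\ge\frac12$, and let $q$ be the largest integer smaller than $p/2$. If $\#K<\binom{n+q}{n}$, then some non-zero polynomial $P$ of degree at most $q$ vanishes on $K$. It is not constant, since $K\neq\varnothing$. The restriction of $P$ to a line with at least $p/2$ points in $K$ is the zero polynomial. So the top homogeneous part of $P$ vanishes on every rich subspace, and it has more than $p^n/2$ zeros. By the Schwartz--Zippel lemma it has at most $qp^{n-1}<p^n/2$ zeros, a contradiction. Thus $\#K\ge\binom{n+q}n\ge(p/2)^n/n!$.

For general $\beta>0$, take the union of the images of $K$ under $\lceil1/\beta\rceil$ independent uniformly distributed elements of $\mathrm{GL}_n(\F_p)$. A given subspace fails to be rich for this union with probability at most $(1-\beta)^{1/\beta}<\frac12$. Hence the first case applies to some such union, whose cardinality is at most $2\#K/\beta$.
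\end{proof}

\subsection{Bounded displacement equivalence}
We use a smooth version of Laczkovich's criterion \cite{La92a}. The matching argument in the proof is his.

\begin{lem}\label{lem:BD}
Let $\rho>0$ and $\kappa<d-1$, and let $\Lambda\subset\R^d$ be a discrete set such that
\begin{equation}\label{eq:smooth}
\Big|\sum_{z\in\Lambda}\varphi\Big(\frac{z-w}R\Big)-\rho R^d\Big|\le C_0R^\kappa\qquad\text{for all }w\in\R^d,\ R=1,2,4,\dots
\end{equation}
Then there is a BD-map from $\Lambda$ onto $\rho^{-1/d}\Z^d$, with displacement bounded in terms of $d,\varphi,\rho,\kappa$ and $C_0$.
\end{lem}

\begin{proof}
Let $\sigma=\sum_{z\in\Lambda}\delta_z-\rho\vol$ and $\varphi_k(z)=2^{-kd}\varphi(2^{-k}z)$. Then $\norm{\sigma*\varphi_k}_\infty\le C_02^{k(\kappa-d)}$. Let $U$ be a finite union of half-open unit cubes with integer vertices, and let $s(U)$ be its surface area. Translating $\one_U$ by $w$ changes it by $O(\abs w s(U))$ in $L^1$. Hence the functions $u_k:=\one_U-\one_U*\varphi_k$ satisfy $\norm{u_k}_1\ll2^ks(U)$. From the identity
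\[
u_{k+1}-u_k=u_{k+1}*\varphi_k-u_k*\varphi_{k+1}
\]
we get $\int(u_{k+1}-u_k)\,d\sigma\ll2^{k(\kappa-d+1)}s(U)$, which is summable in $k$. The function $u_0$ is bounded by $1$ and is supported on $O(s(U))$ unit cubes. Each of these has bounded $\abs\sigma$-measure, by \eqref{eq:smooth} with $R=1$. Finally, $\int u_k\,d\sigma\to\sigma(U)$ because $\norm{\sigma*\varphi_k}_\infty\to0$. Summing over $k$ gives
\begin{equation}\label{eq:lacz}
\abs{\#(\Lambda\cap U)-\rho\vol(U)}\le C_1s(U).
\end{equation}
After increasing $C_1$, this also holds with $\rho^{-1/d}\Z^d$ in place of $\Lambda$.

Partition $\R^d$ into a grid of cubes of integer side $l\ge4dC_1/\rho$. Let $F$ be a finite subset of one of the two point sets. Let $U$ be the union of the cubes that meet $F$, and let $U'$ be the union of these cubes and all their neighbors. Every face in $\partial U$ or in $\partial U'$ is a face of a cube in $U'\smallsetminus U$, so
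\[
s(U)+s(U')\le\frac{4d}l\vol(U'\smallsetminus U).
\]
By \eqref{eq:lacz}, the other point set has at least $\#F$ points in $U'$, and they all lie within distance $2l\sqrt d$ of $F$. Hall's theorem for locally finite bipartite graphs now gives a bijection with displacement at most $2l\sqrt d$.
\end{proof}

\section{Proofs of Corollary \ref{cor:squaring} and Proposition \ref{prop:sharp}}\label{sec:cor}

The first proof in this section relies on Theorem \ref{thm:main}, which is proved in \S\ref{sec:main}.

\begin{proof}[Proof of Corollary \ref{cor:squaring}(1)]
Take $d=2$. For almost every $g\in\mathrm{SL}_{m+2}(\R)$, the lattice $L=g\Z^{m+2}$ is irrational and satisfies the conclusion of Theorem \ref{thm:main} for both $A$ and $B$. Its projection $\Gamma$ to $\R^m$ is generated by the columns $u_1,\dots,u_{m+2}$ of the matrix formed by the last $m$ rows of $g$. The map that sends $g$ to this matrix is a submersion onto the set of $m\times(m+2)$ matrices of rank $m$. Hence almost every tuple $(u_1,\dots,u_{m+2})$ arises from such a $g$.

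Let $y_0\in\R^m$ and $x=(0,y_0)$. The two projections identify $A\cap(y_0+\Gamma)$ with $\Lambda(L,A,x)$, and $B\cap(y_0+\Gamma)$ with $\Lambda(L,B,x)$. By Theorem \ref{thm:main} there is a BD-map between these cut-and-project sets with displacement at most $C$, where $C$ does not depend on $y_0$. It induces a bijection $A\cap(y_0+\Gamma)\to B\cap(y_0+\Gamma)$ that moves each point by an element of the finite set
\[
\{y\in B-A\mid(z,y)\in L\text{ for some }z\text{ with }\abs z\le C\}\subset\Gamma .
\]
Choosing one such bijection for each coset of $\Gamma$ gives a $\Gamma$-equidecomposition.

For measurability we use a theorem of Cie\'sla and Sabok \cite[Corollary 3]{CS}. It concerns a free probability preserving action of $\Z^r\times\Delta$, with $\Delta$ finite. A set is \emph{uniform} if it occupies a proportion bounded away from zero of all large boxes $[0,N]^r\times\Delta$ in almost every orbit. The theorem states that two measurable uniform sets that are equidecomposable are so with measurable pieces.

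Choose a lattice $\Gamma_0\subset\Gamma$ of $\R^m$ such that $A\cup B$ projects injectively to $\R^m/\Gamma_0$. The finitely generated abelian group $\Gamma/\Gamma_0$ acts freely on this torus, and the action is minimal because $\Gamma$ is dense. By minimality, sets with non-empty interior are uniform. So the theorem applies to the images of $A$ and $B$. Since $A$ and $B$ are bounded, the resulting equidecomposition lifts to $\R^m$ after a finite measurable refinement.
\end{proof}

The next argument follows an idea from the theory of bounded remainder sets: an orbit that meets the boundary exactly once prevents bounded discrepancy. Compare \cite{Oren,GL}.

\begin{proof}[Proof of Corollary \ref{cor:squaring}(2)]
Suppose that a ball $A$ of radius $r$ and a cube $B$ are $\Gamma$-equidecomposable.

Assume first that $\Gamma$ is orthogonal to a unit vector $\omega$. The sections of $A$ and $B$ by each hyperplane $\{y\cdot\omega=t\}$ are then equidecomposable by translations. They have the same $(m-1)$-dimensional volume, because Lebesgue measure has a finitely additive translation invariant extension to all sets. Just to the right of the left endpoint $t_0$ of its support, the section volume of the cube is a constant times a power of $t-t_0$. For the ball it is a constant times $\big((t-t_0)(2r+t_0-t)\big)^{(m-1)/2}$. As $m\ge2$, this is a contradiction.

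So $\Gamma$ spans $\R^m$. If $\Gamma$ is discrete, it is generated by $m$ vectors and we may add another one. We may thus assume that $\Gamma=\Gamma_0\oplus\Z u$, where $\Gamma_0$ is a lattice, and that $\Gamma$ is not discrete. Its closure $G$ is a countable union of cosets of a linear subspace $H\neq\{0\}$. Choose $w\in\partial A$ such that
\begin{itemize}
\item[(i)] $w$ is the only point of $w+\Gamma$ in $\partial A\cup\partial B$;
\item[(ii)] $w+H$ is not tangent to $\partial A$;
\item[(iii)] $w+G$ misses every $H$-invariant hyperplane that contains a facet of $B$.
\end{itemize}
This is possible, since the conditions exclude only the points of the sphere that lie on countably many hyperplanes. Let $Y$ be the set of $y\in w+G$ for which $y+\Gamma$ misses $\partial A\cup\partial B$. It is $\Gamma$-invariant, and by (iii) it contains almost every point of $w+H$. By (ii), $Y$ accumulates at $w$ both from inside and from outside of $A$.

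For integers $a\le b$ put
\[
S_y(a,b):=\sum_{a\le j<b}\ \sum_{v\in\Gamma_0}(\one_A-\one_B)(y+ju+v).
\]
The equidecomposition changes the index $j$ by a bounded amount, and every coset of $\Gamma_0$ has a bounded number of points in $A\cup B$. So the integers $S_y(a,b)$ are uniformly bounded. Choose $y_0\in Y$ and $N\ge0$ such that $S:=S_{y_0}(0,N)$ has the largest absolute value among all $S_y(a,b)$ with $y\in Y$. Then $S_y(0,N)=S$ for all $y$ in an open $\Gamma_0$-invariant neighborhood $U$ of $y_0$.

Both the positive and the negative multiples of $u$ are dense in the compact group $G/\Gamma_0$. Hence there are $a\le-N$ and $b>0$ with $w+au\in U$ and $w+bu\in U$. For $y\in Y$ close to $w$ we then have $S_y(a,a+N)=S_y(b,b+N)=S$, and so
\[
S_y(a,b+N)=S_y(a,b)+S,\qquad S_y(a+N,b)=S_y(a,b)-S .
\]
The maximality of $\abs S$ forces $S_y(a,b)=0$. On the other hand, by (i) the function $y\mapsto S_y(a,b)-\one_A(y)$ is constant near $w$. This is impossible, as $Y$ accumulates at $w$ from both sides of $\partial A$.
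\end{proof}

\begin{lem}\label{lem:fourier}
Let $L$ be irrational, and suppose that $\Lambda=\Lambda(L,W,x)$ is uniformly spread for some $x$. Then there is $C>0$ such that $|\widehat{\one_W}(\xi)|\le C\abs\zeta$ for all non-zero $(\zeta,\xi)\in L^*$.
\end{lem}

\begin{proof}
Fix a BD-map from $\Lambda$ onto a lattice $\Lambda_0$. We have $\zeta\ne0$ by irrationality, and $\widehat{\one_W}$ is bounded. So we may assume that $\zeta$ is shorter than every non-zero vector of $\Lambda_0^*$. Then $e(\zeta\cdot z)$ has mean zero on $\Lambda_0$. Comparing each point of $\Lambda$ with its image, we get
\[
\limsup_{R\to\infty}\frac1{\vol(B_R)}\Big|\sum_{z\in\Lambda\cap B_R}e(\zeta\cdot z)\Big|\ll\abs\zeta .
\]
For $(z,y)\in L+x$ we have $e(\zeta\cdot z)=e((\zeta,\xi)\cdot x)\,e(-\xi\cdot y)$. So by \eqref{eq:weyl} the left hand side equals $|\widehat{\one_W}(\xi)|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
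(1) The function $\one_W$ does not agree almost everywhere with a continuous function, so $\widehat{\one_W}\notin L^1$. Since $d=1$, the set $\{(\zeta,\xi)\mid j\abs\zeta<|\widehat{\one_W}(\xi)|\}$ has infinite volume for every integer $j\ge1$. Almost surely each of these sets contains a non-zero point of $L^*$, and Lemma \ref{lem:fourier} applies.

(2) Since $d\le m$, the sets $\{(\zeta,\xi)\mid\abs\xi>j,\ j\abs\zeta\abs\xi<1\}$ have infinite volume. So almost surely there are $(\zeta_j,\xi_j)\in L^*$ with $\abs{\xi_j}\to\infty$ and $\abs{\zeta_j}\abs{\xi_j}\to0$. The convex bodies form a Baire space in the Hausdorff metric, and the sets
\[
\mathcal F_C:=\{W\mid|\widehat{\one_W}(\xi_j)|\le C\abs{\zeta_j}\text{ for all }j\},\qquad C=1,2,\dots,
\]
are closed. By Lemma \ref{lem:fourier}, it suffices to show that they have empty interior.

Suppose that $W$ is an interior point of $\mathcal F_C$. Put $\omega_j=\xi_j/\abs{\xi_j}$ and $t_j=\max_{y\in W}y\cdot\omega_j-\delta$, where $\delta>0$ is small and independent of $j$. Then $W\cap\{y\cdot\omega_j\le t\}\in\mathcal F_C$ for all $j$ and all $t\ge t_j$. Subtracting two of these bodies, we see that the slab
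\[
P_j:=W\cap\Big\{t_j<y\cdot\omega_j\le t_j+\frac1{4\abs{\xi_j}}\Big\}
\]
satisfies $|\widehat{\one_{P_j}}(\xi_j)|\le2C\abs{\zeta_j}$. By convexity, $W$ contains a ball centered on $\{y\cdot\omega_j=t_j\}$ whose radius does not depend on $j$. Thus $\vol(P_j)\ge c/\abs{\xi_j}$ for some $c>0$ and all large $j$. On $P_j$ the phase $\xi_j\cdot y$ varies by at most $\frac14$, so $|\widehat{\one_{P_j}}(\xi_j)|\ge\vol(P_j)/\sqrt2$. This contradicts $\abs{\zeta_j}\abs{\xi_j}\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The main step is the following proposition. By Lemma \ref{lem:random}, the typical size of $D_f(L,x)$ at a typical point $x$ is at most about $\norm f_2$. The proposition gives a comparable bound at all points $x$, at the cost of a factor $\sqrt p$.

\begin{prop}\label{prop:key}
Let $n\ge2$, and let $f:\R^n\to[0,1]$ be a smooth function supported in a compact set $E$. Let $Q=\prod_{i=1}^n[0,r_i]$ and $V>0$ satisfy
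\[
\int f\le V\qquad\text{and}\qquad r^{2\alpha}\norm{\partial^\alpha f}_2^2\le V\quad\text{for all }\alpha\in\{0,1\}^n,
\]
where $r^\alpha=\prod_ir_i^{\alpha_i}$. Then for every prime $p$ and every $\lambda>0$,
\begin{equation}\label{eq:key}
\mu\Big\{L\ \Big|\ \sup_{x\in\R^n}\abs{D_f(L,x)}>\lambda\Big\}\ll\frac{pV}{\lambda^2}+\frac p\lambda+\frac{\vol(E-E)}{p^n}+\frac1{p^{n-1}\vol(Q)},
\end{equation}
with an implied constant that depends only on $n$.
\end{prop}

\begin{proof}
We may assume that $pV/\lambda^2\le\frac1{32}$ and $p/\lambda\le\frac1{32}$, since otherwise there is nothing to prove. Let $(L,M)$ be the random pair of Lemma \ref{lem:hecke}. Call the pair \emph{unbalanced} if there is $x\in\R^n$ such that
\begin{equation}\label{eq:unbalanced}
\abs{D_f(M,x+v)}>\lambda/2\quad\text{for at least }p/2\text{ of the classes }v\in L/M .
\end{equation}
This is an open condition on the pair. We bound its probability from below by conditioning on $L$, and from above by conditioning on $M$.

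\smallskip
\emph{Step 1: conditioning on $L$.} Suppose that $pL$ has no non-zero point in $E-E$, and that $\Delta:=\abs{D_f(L,x)}>\lambda$ for some $x$. Fix such an $x$ and put $S=\sum_{v\in L}f(x+v)$, so that $S\le V+\Delta$. We realize $M$ as the kernel of a uniformly distributed non-zero homomorphism $\chi:L\to\F_p$. Let $s\in\F_p$ be uniformly distributed and independent of $\chi$, and set
\[
Y(\chi,s):=p\sum_{v\in L,\ \chi(v)=s}f(x+v).
\]
For every $\chi$ the mean of $Y$ over $s$ is $S$. Moreover, $Y(\chi,s)-\int f=D_f(M,x+v)$ whenever $\chi(v)=s$.

If $v,v'\in L$ are distinct and $x+v,\,x+v'\in E$, then $v-v'\notin pL$, and so
\[
\PP\big(\chi(v)=\chi(v')\big)=\frac{p^{n-1}-1}{p^n-1}\le\frac1p .
\]
As $0\le f\le1$, it follows that
\[
\E\,Y^2=p\sum_{v,v'\in L}f(x+v)f(x+v')\,\PP\big(\chi(v)=\chi(v')\big)\le pS+S^2 .
\]
By Chebyshev's inequality,
\[
\PP\big(\abs{Y-S}>\Delta/2\big)\le\frac{4p(V+\Delta)}{\Delta^2}\le\frac{4pV}{\lambda^2}+\frac{4p}\lambda\le\frac14 .
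\]
Hence for at least half of the homomorphisms $\chi$, at least half of the values $s$ satisfy $\abs{Y-S}\le\Delta/2$. For these values $\abs{Y-\int f}\ge\Delta/2>\lambda/2$, so the pair $(L,\ker\chi)$ is unbalanced.

By \eqref{eq:siegel}, the assumption on $pL$ fails with probability at most $\vol(E-E)/p^n$. We conclude that
\begin{equation}\label{eq:step1}
\mu\Big\{L\ \Big|\ \sup_x\abs{D_f(L,x)}>\lambda\Big\}\le2\,\PP(\text{unbalanced})+\frac{\vol(E-E)}{p^n}.
\end{equation}

\smallskip
\emph{Step 2: conditioning on $M$.} Let $\beta(M)$ be the proportion of the lattices $L\supset M$ of index $p$ for which $(L,M)$ is unbalanced. By Lemma \ref{lem:hecke}, $\PP(\text{unbalanced})=\E\,\beta(M)$. Define
\[
D^*(M,x):=\max_{u\in Q}\abs{D_f(M,x+u)},\qquad\Omega_M:=\{x\in\R^n/M\mid D^*(M,x)>\lambda/2\}.
\]
We claim that
\begin{equation}\label{eq:step2}
\nu_M(\Omega_M)\ge c_n\beta(M)\qquad\text{whenever }Q+p^{-1}M=\R^n .
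\end{equation}
Fix any $x_0\in\R^n$ and consider the set
\[
K(x_0):=\{w\in p^{-1}M/M\mid x_0+w\in\Omega_M\}\subset p^{-1}M/M\cong\F_p^n .
\]
Suppose that $(L,M)$ is unbalanced, and let $x$ be as in \eqref{eq:unbalanced}. Write $x=x_0+w+u$ with $w\in p^{-1}M$ and $u\in Q$. Then $w+v\in K(x_0)$ for at least $p/2$ of the classes $v\in L/M$. In other words, the subspace $L/M$ is rich for $K(x_0)$. Lemma \ref{lem:kakeya} therefore gives $\#K(x_0)\ge c_n\beta(M)p^n$ for every $x_0$. The mean of $\#K(x_0)$ over $x_0\in\R^n/M$ is $p^n\nu_M(\Omega_M)$, and \eqref{eq:step2} follows.

\smallskip
\emph{Step 3: the size of $\Omega_M$.} A smooth function $F$ on $[0,r]$ satisfies $\max\abs F\le\frac1r\int_0^r(\abs F+r\abs{F'})$. We apply this in each coordinate. Since $\partial^\alpha D_f=D_{\partial^\alpha f}$, we obtain
\[
D^*(M,x)\le\sum_{\alpha\in\{0,1\}^n}\frac{r^\alpha}{\vol(Q)}\int_Q\abs{D_{\partial^\alpha f}(M,x+u)}du .
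\]
Recall that $M$ is a random lattice of covolume $p$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:random}(1),
\[
\E\norm{D^*(M,\cdot)}^2_{L^2(\nu_M)}\le2^n\sum_\alpha r^{2\alpha}\,p\norm{\partial^\alpha f}_2^2\le4^npV .
\]
Thus $\E\,\nu_M(\Omega_M)\le4^{n+1}pV/\lambda^2$. The lattice $p^{-1}M$ is a random lattice of covolume $p^{1-n}$. So \eqref{eq:step2} and Lemma \ref{lem:random}(2) give
\[
\E\,\beta(M)\le\frac{4^{n+1}pV}{c_n\lambda^2}+\frac{2^{n+1}}{p^{n-1}\vol(Q)} .
\]
Together with \eqref{eq:step1}, this proves \eqref{eq:key}.
\end{proof}

We now approximate $\one_W$ by the sum of a slowly varying function and of functions supported on thin layers around $\partial W$. The slowly varying part is handled by Poisson summation, and each layer by Proposition \ref{prop:key}.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Since $\kappa_0<d$, we may assume that $\kappa<d$. Implied constants may depend on $d,m,W,\varphi$ and on the exponents chosen below, but not on $j$, $k$ or $x$.

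\smallskip
\emph{Step 1: exponents.} Put
\[
\tau:=\frac{d-\kappa}\gamma,\qquad a(t):=\max\Big\{\frac dn,\ \frac{mt-d}{n-1}\Big\},\qquad b(t):=a(t)+d-\gamma t .
\]
We claim that there are $\theta\in(0,\tau]$ and $\eta>0$ such that
\begin{equation}\label{eq:exponents}
m\theta+(n+1)\eta\le d\qquad\text{and}\qquad b(t)\le2\kappa-4\eta\quad\text{for }\theta<t\le\tau .
\end{equation}
If $\tau<d/m$, take $\theta=\tau$ and $\eta$ small. Suppose that $\tau\ge d/m$. The two inequalities contained in \eqref{eq:kappa} are equivalent to
\[
b\Big(\frac dm\Big)=\frac dn+d-\frac{\gamma d}m<2\kappa\qquad\text{and}\qquad\frac{m\tau-d}{n-1}<\kappa .
\]
If $a(\tau)=d/n$, then $b(\tau)\le b(d/m)<2\kappa$. Otherwise $b(\tau)=\frac{m\tau-d}{n-1}+\kappa<2\kappa$. The function $b$ is convex, so $b<2\kappa$ on $[d/m,\tau]$. By continuity, \eqref{eq:exponents} holds for $\theta$ slightly smaller than $d/m$ and $\eta$ small enough. This proves the claim.

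Since $d-\gamma t\ge\kappa$ for $t\le\tau$, it follows from \eqref{eq:exponents} that
\begin{equation}\label{eq:a}
a(t)\le\kappa-4\eta\quad\text{for }\theta<t\le\tau .
\end{equation}

\smallskip
\emph{Step 2: decomposition of the window.} Let $\eps_j=2^{-j}$ for $j\ge0$. Fix a smooth probability density supported in the unit ball of $\R^m$, and let $\psi_j$ be its rescaling to the ball of radius $\eps_j/2$. Let $g_j^+$ be the convolution of $\psi_j$ with the indicator function of $W^{(+3\eps_j/2)}$. It equals $1$ on $W^{(+\eps_j)}$ and vanishes outside $W^{(+2\eps_j)}$. Define $1-g_j^-$ in the same way, starting from $\R^m\smallsetminus W$. Then
\[
0\le g_{j-1}^-\le g_j^-\le\one_W\le g_j^+\le g_{j-1}^+\le1 .
\]
The functions $g_j^\pm$ are supported in a fixed ball and agree with $\one_W$ outside $(\partial W)^{(+2\eps_j)}$. Their derivatives of order $q$ are $O_q(\eps_j^{-q})$.

For $R=2^k$ with $k\ge1$, let $j_0=\lfloor\theta k\rfloor$ and $j_1=\lfloor\tau k\rfloor$, and define
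\[
F_k^\pm(z,y):=\varphi(z/R)\,g_{j_0}^\pm(y),\qquad f_{k,j}^\pm(z,y):=\pm\varphi(z/R)\big(g_{j-1}^\pm(y)-g_j^\pm(y)\big).
\]
These functions are smooth and take values in $[0,1]$, and
\begin{equation}\label{eq:telescope}
\varphi(z/R)\,g_{j_1}^\pm(y)=F_k^\pm(z,y)\mp\sum_{j_0<j\le j_1}f_{k,j}^\pm(z,y).
\end{equation}

\smallskip
\emph{Step 3: the slowly varying part.} For every $q\ge1$, integration by parts gives
\[
|\widehat{F_k^\pm}(\zeta,\xi)|\ll_qR^d\,(1+R\abs\zeta)^{-q}\,(1+R^{-\theta}\abs\xi)^{-q}.
\]
Let $T_k=\{(\zeta,\xi)\mid\abs\zeta\le R^{\eta-1},\ \abs\xi\le R^{\theta+\eta}\}$. By \eqref{eq:exponents} we have $\vol(T_k)\ll R^{m\theta+n\eta-d}\le R^{-\eta}$. For $q$ large enough we also have
\[
\int_{\R^n\smallsetminus T_k}|\widehat{F_k^\pm}|\ll R^{m\theta-\eta(q-n)}\le R^{-1}.
\]
We apply \eqref{eq:siegel} to $L^*$, and then Markov's inequality and the Borel--Cantelli lemma. For almost every $L$ and all large $k$, we find that $L^*\cap T_k=\{0\}$ and that the sum of $|\widehat{F_k^\pm}|$ over $L^*\smallsetminus T_k$ is at most $1$. By Poisson summation,
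\begin{equation}\label{eq:low}
\sup_x\big|D_{F_k^\pm}(L,x)\big|\le1 .
\end{equation}

\smallskip
\emph{Step 4: the layers.} Let $j_0<j\le j_1$ and $t=j/k$. Then $\eps_j=R^{-t}$ and $\theta<t\le\tau$. We apply Proposition \ref{prop:key} to $f=f_{k,j}^\pm$ and $Q=[0,R]^d\times[0,\eps_j]^m$. The support $E$ of $f$ is contained in $(R\operatorname{supp}\varphi)\times(\partial W)^{(+4\eps_j)}$, and $r^\alpha\partial^\alpha f\ll1$ for $\alpha\in\{0,1\}^n$. As $W$ is $\gamma$-regular, the hypotheses hold with
\[
V\ll R^{d-\gamma t},\qquad\vol(E-E)\ll R^d,\qquad\vol(Q)=R^{d-mt}.
\]
Take $\lambda=R^{\kappa-\eta}$, and use Bertrand's postulate to choose a prime $p$ with $R^{a(t)+\eta}\le p\le2R^{a(t)+\eta}$. By \eqref{eq:exponents}, \eqref{eq:a} and the definition of $a(t)$, the four terms in \eqref{eq:key} satisfy
\begin{align*}
\frac{pV}{\lambda^2}&\ll R^{b(t)-2\kappa+3\eta}\le R^{-\eta},&
\frac p\lambda&\ll R^{a(t)-\kappa+2\eta}\le R^{-2\eta},\\
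\frac{\vol(E-E)}{p^n}&\ll R^{-n\eta},&
\frac1{p^{n-1}\vol(Q)}&\le R^{-(n-1)\eta}.
\end{align*}
For each $k$ there are at most $\tau k$ values of $j$, and $\sum_kk2^{-\eta k}<\infty$. By the Borel--Cantelli lemma, for almost every $L$ and all large $k$,
\begin{equation}\label{eq:high}
\sum_{j_0<j\le j_1}\sup_x\big|D_{f_{k,j}^\pm}(L,x)\big|\le\tau kR^{\kappa-\eta}\ll R^\kappa .
\end{equation}

\smallskip
\emph{Step 5: conclusion.} By $\gamma$-regularity,
\[
R^d\Big|\int g_{j_1}^\pm-\vol(W)\Big|\ll R^{d-\gamma\tau}=R^\kappa .
\]
Combining this with \eqref{eq:telescope}, \eqref{eq:low} and \eqref{eq:high}, we obtain for almost every $L$, all large $k$ and all $x$,
\[
\sum_{(z,y)\in L+x}\varphi(z/R)\,g_{j_1}^\pm(y)=\vol(W)R^d+O(R^\kappa).
\]
If $L$ is irrational, then $\sum_{z\in\Lambda(L,W,x)}\varphi(z/R)$ lies between these two sums. For each of the finitely many remaining values of $k$ this quantity is bounded uniformly in $x$, so these values affect only the constant $C$.
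\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma_0=\frac m{(d-1)n}<1$. By \eqref{eq:hyp}, the window $W$ is $\gamma$-regular for some $\gamma\in(\gamma_0,1]$. Both expressions in \eqref{eq:kappa} are strictly decreasing in $\gamma$. Since $d\ge2$, their values at $\gamma_0$ satisfy
\[
\frac d2+\frac{d-2}2\cdot\frac d{(d-1)n}\le d-1\qquad\text{and}\qquad\frac{d\big((d-1)n-1\big)}{dn-1}<d-1 .
\]
Hence $\kappa_0<d-1$, and we apply Theorem \ref{thm:count} with some $\kappa\in(\kappa_0,d-1)$. Note that $\Lambda(L,W,x)-w=\Lambda(L,W,x-(w,0))$ for all $w\in\R^d$. So for almost every $L$, all the sets $\Lambda(L,W,x)$ satisfy \eqref{eq:smooth}, with $\rho=\vol(W)$ and with a constant $C_0$ that does not depend on $x$. Lemma \ref{lem:BD} completes the proof.
\end{proof}

\begin{thebibliography}{ORW2}

\bibitem[AM]{AM} J. S. Athreya and G. A. Margulis, \emph{Logarithm laws for unipotent flows, I}, J. Mod. Dyn. 3 (2009).

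\bibitem[BG]{BG} M. Baake and U. Grimm, \emph{Aperiodic Order, Vol. 1}, Cambridge University Press, 2013.

\bibitem[CS]{CS} T. Cie\'sla and M. Sabok, \emph{Measurable Hall's theorem for actions of abelian groups}, J. Eur. Math. Soc. 24 (2022); arXiv:1903.02987.

\bibitem[DD]{DD} M. Dhar and Z. Dvir, \emph{Linear hashing with $\ell_\infty$ guarantees and two-sided Kakeya bounds}, Proc. FOCS 2022.

\bibitem[DO]{DO} M. Duneau and C. Oguey, \emph{Displacive transformations and quasicrystalline symmetries}, J. Physique 51 (1990).

\bibitem[Dv]{Dvir} Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. 22 (2009).

\bibitem[EOT]{EOT} J. Ellenberg, R. Oberlin and T. Tao, \emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields}, Mathematika 56 (2010).

\bibitem[EGKL]{EGKL} M. M. Etkind, S. Grepstad, M. N. Kolountzakis and N. Lev, \emph{Bounded remainder sets, bounded distance equivalent cut-and-project sets, and equidecomposability}, arXiv:2511.21148.

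\bibitem[FGS]{FGS} D. Frettl\"oh, A. Garber and L. Sadun, \emph{Number of bounded distance equivalence classes in hulls of repetitive Delone sets}, arXiv:2101.02514.

\bibitem[GL]{GL} S. Grepstad and N. Lev, \emph{Sets of bounded discrepancy for multi-dimensional irrational rotation}, Geom. Funct. Anal. 25 (2015).

\bibitem[H1]{Ha1} A. Haynes, \emph{Equivalence classes of codimension one cut-and-project nets}, arXiv:1311.7277.

\bibitem[H2]{Ha2} A. Haynes, \emph{A cut-and-project set which is not bi-Lipschitz equivalent to a lattice}, arXiv:2610.27640.

\bibitem[HKW]{HKW} A. Haynes, M. Kelly and B. Weiss, \emph{Equivalence relations on separated nets arising from linear toral flows}, Proc. London Math. Soc. 109 (2014).

\bibitem[HK]{HK} A. Haynes and H. Koivusalo, \emph{Constructing bounded remainder sets and cut-and-project sets which are bounded distance to lattices}, arXiv:1402.2125.

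\bibitem[K]{Kesten} H. Kesten, \emph{On a conjecture of Erd\H{o}s and Sz\"usz related to uniform distribution mod 1}, Acta Arith. 12 (1966).

\bibitem[KL]{KL} H. Koivusalo and J. Lagac\'e, \emph{Sharp density discrepancy for cut and project sets: an approach via lattice point counting}, with an appendix by M. Bj\"orklund and T. Hartnick, arXiv:2401.01803.

\bibitem[L1]{La90} M. Laczkovich, \emph{Equidecomposability and discrepancy; a solution of Tarski's circle-squaring problem}, J. Reine Angew. Math. 404 (1990).

\bibitem[L2]{La92a} M. Laczkovich, \emph{Uniformly spread discrete sets in $\R^d$}, J. London Math. Soc. 46 (1992).

\bibitem[L3]{La92b} M. Laczkovich, \emph{Decomposition of sets with small boundary}, J. London Math. Soc. 46 (1992).

\bibitem[Lu]{Lund} B. Lund, \emph{Two-sided linear hashing and quadratic density bounds for smooth lattice coverings}, arXiv:2609.20351.

\bibitem[MU]{MU} A. S. Marks and S. T. Unger, \emph{A new proof of Laczkovich's circle squaring theorem I}, preprint.

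\bibitem[ORW1]{ORW1} O. Ordentlich, O. Regev and B. Weiss, \emph{New bounds on the density of lattice coverings}, J. Amer. Math. Soc. 35 (2022).

\bibitem[ORW2]{ORW2} O. Ordentlich, O. Regev and B. Weiss, \emph{Bounds on the density of smooth lattice coverings}, arXiv:2311.04644.

\bibitem[O]{Oren} I. Oren, \emph{Admissible functions with multiple discontinuities}, Israel J. Math. 42 (1982).

\bibitem[RSW]{RSW} R. R\"uhr, Y. Smilansky and B. Weiss, \emph{Classification and statistics of cut-and-project sets}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Si]{Siegel} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).

\bibitem[SS1]{SS} Y. Smilansky and Y. Solomon, \emph{A dichotomy for bounded displacement equivalence of Delone sets}, arXiv:2011.00106.

\bibitem[SS2]{SSsurvey} Y. Smilansky and Y. Solomon, \emph{BiLipschitz and bounded displacement equivalence of Delone sets}, arXiv:2609.01763.

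\bibitem[So1]{So14} Y. Solomon, \emph{A simple condition for bounded displacement}, J. Math. Anal. Appl. 414 (2014).

\bibitem[So2]{So20} Y. Solomon, \emph{Continuously many bounded displacement non-equivalences in substitution tiling spaces}, arXiv:2004.07387.

\end{thebibliography}

\end{document}
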